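\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\nn}{\mathfrak{n}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[On the Kauffman bracket in an arbitrary $3$-manifold]{On the Kauffman bracket of links in an arbitrary $3$-manifold}
\author{Claude}
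\date{Autonomous unpublished manuscript}

\begin{abstract} Let $M$ be an oriented $3$-manifold. We prove that the empty link is non-zero in the Kauffman bracket skein module of $M$ over $\BQ(A)$. Equivalently, the Kauffman bracket extends from links in a ball to all links in $M$.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Skein modules were introduced by Przytycki \cite{P1} and Turaev \cite{T} as a way of carrying the Jones polynomial over to $3$-manifolds other than $S^3$. We use the version based on Kauffman's bracket \cite{K}, with coefficients in the field $\BQ(A)$ of rational functions. For an oriented $3$-manifold $M$, the vector space $K(M)$ is spanned by the isotopy classes of framed unoriented links in $M$, among them the empty link $\emptyset$, subject to the local relations
\[ L_\times=A\,L_0+A^{-1}L_\infty, \qquad L\sqcup \text{unknot}=(-A^2-A^{-2})\,L .\]

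By a {\em Kauffman bracket on $M$} we mean a linear form $K(M)\to\BQ(A)$ which sends $\emptyset$ to $1$. This is an isotopy invariant of links in $M$ which obeys the relations above and agrees with the usual bracket on links contained in a ball. So it is an extension of the Jones polynomial to $M$. One exists precisely when $\emptyset\ne0$ in $K(M)$.

Brackets are known to exist on lens spaces and on $S^2\times S^1$ (Hoste and Przytycki \cite{HP1,HP2}), on the product of a closed surface and a circle (March\'e and Santharoubane \cite{MS}, Gilmer and Masbaum \cite{GM}; see also \cite{DW}), and on all rational homology spheres (Detcherry, Kalfagianni and Sikora \cite[Theorem 1.7]{DKS}). Their existence passes to connected sums \cite{P3} and to submanifolds. For a general closed $M$, Gunningham, Jordan and Safronov \cite{GJS} showed that $K(M)$ is finite dimensional, and Belletti \cite{Be} has given an explicit upper bound for the dimension. These results do not say whether a given link survives in $K(M)$. To our knowledge, the existence of a bracket has remained open for closed manifolds of positive first Betti number, outside special families.

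We show that there is no obstruction.

\begin{thm}\label{main} For every oriented $3$-manifold $M$, the empty link is non-zero in $K(M)$. Thus every oriented $3$-manifold has a Kauffman bracket.
\end{thm}

No compactness is assumed. The theorem is stronger than the assertion $K(M)\neq0$ of \cite[Conjecture 1.6]{DKS}, since a non-zero linear form on $K(M)$ could vanish on every link in a ball.

Our construction follows the geometric decomposition of $M$, and the result remembers the geometry. A framed knot in a hyperbolic manifold $\Gamma\backslash\mathbb H^3$ gives a loop in the frame bundle $\Gamma\backslash\PSL_2(\BC)$, whose fundamental group is the preimage of $\Gamma$ in $\SL_2(\BC)$. We denote the trace of this loop by $\chi$, and we extend $\chi$ multiplicatively to links. Up to sign, it is the trace of the holonomy. We regard $\BQ(A)$ as a subfield of $\BC((h))$ by putting $A=e^h$.

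\begin{thm}\label{geom} Let $M$ be closed, oriented and irreducible, with infinite fundamental group. There is a $\BQ(A)$-linear map $\Phi:K(M)\to\BC((h))$ such that $\Phi(\emptyset)=1$ and
\[\Phi(L)=\chi(L)+O(h)\]
for every link $L$ contained in the union of the hyperbolic pieces of $M$.
\end{thm}

Note that when two hyperbolic pieces are adjacent, no representation of $\pi_1(M)$ restricts to both holonomies, because the two cusp shapes differ.

\begin{cor}\label{field} For such an $M$, let $k$ be the compositum of the trace fields of its hyperbolic pieces. Then $\dim K(M)\ge[k:\BQ]$.
\end{cor}

\section{Evaluation maps}\label{s2}

Our treatment of the Seifert pieces adapts a computation of Gilmer and Masbaum \cite{GM}. They evaluate an infinite family of quantum invariants on a skein class and keep only the germ of the result. The Witten--Reshetikhin--Turaev invariants at almost all roots of unity give in this way a $\BQ(A)$-linear map $\ev$ from $K(M)$ to a large space of germs. On $\Sigma_g\times S^1$ they compute $\ev$ from the Verlinde formula for colored fibers, and they show that the terms of the answer can be separated over $\BQ(A)$. The theorem of \cite{DKS} quoted above is also proved with $\ev$.

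We cannot show that $\ev(\emptyset)\ne0$ for a general $M$. Instead we cut $M$ along tori, give each piece an evaluation map of its own, and glue these maps.

Let $Z$ be a disjoint union of oriented tori. Its {\em quantum torus} $\TT(Z)$ is the $\BQ(A)$-algebra with basis $X^\gamma$, $\gamma\in H_1(Z;\BZ)$, and product
\[X^\gamma X^\delta=A^{\gamma\cdot\delta}X^{\gamma+\delta}.\]
By Frohman and Gelca \cite{FG}, sending an essential simple closed curve $\gamma$ to $X^\gamma+X^{-\gamma}$ identifies the skein algebra $K(Z)=K(Z\times[0,1])$ with the subalgebra fixed by the involutions $\gamma\mapsto-\gamma$ of the individual tori. This also holds over $\BZ[A^{\pm1}]$. By a basis $\mu,\lambda$ of a torus we always mean one with $\lambda\cdot\mu=1$. If two curves $\gamma,\delta$ meet once, then $\gamma\delta$ and $\delta\gamma$ have the same $\BQ(A)$-span as the curves $\gamma\pm\delta$. It follows that $\mu$ and $\lambda$ generate the skein algebra of the torus over $\BQ(A)$.

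If $\partial Y$ consists of tori, then $K(Y)$ is a left $K(\partial Y)$-module. An {\em evaluation map} for $Y$ is a $K(\partial Y)$-linear map from $K(Y)$ to a $\TT(\partial Y)$-module. We need two kinds of target.

First, for a torus $T$ with basis $\mu,\lambda$ and a sign $\epsilon$, let
\[\PP(\lambda,\epsilon)=\TT(T)\big/\TT(T)(X^\lambda-\epsilon).\]
This is the space $\BQ(A)[x^{\pm1}]$, on which $X^\mu$ acts as $x$ and $X^\lambda g(x)=\epsilon\, g(A^2x)$.

\begin{prop}\label{pants} Let $P$ be a pair of pants, and let $\lambda_1,\lambda_2,\lambda_3$ be the fibers on the boundary tori of $P\times S^1$. There is an evaluation map
\[K(P\times S^1)\to\PP(\lambda_1,1)\otimes\PP(\lambda_2,1)\otimes\PP(\lambda_3,1)\]
which sends $\emptyset$ to $1\otimes1\otimes1$.
\end{prop}

Let $V$ be a solid torus with meridian $m$ and longitude $\ell$, where $m\cdot\ell=1$. Then $K(V)$ has the basis $e_0=\emptyset$, $e_1=\ell$, $e_{k+1}=\ell e_k-e_{k-1}$, and $m$ acts on $e_k$ as $-A^{2k+2}-A^{-2k-2}$. Comparing the actions of $m$ and $\ell$, we see that
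\begin{equation}\label{solid} K(V)\to\PP(m,-1),\qquad e_k\mapsto (X^{(k+1)\ell}-X^{-(k+1)\ell})\cdot1 \end{equation}
is an evaluation map.

Second, let $Z$ consist of $n$ tori with bases $\mu_i,\lambda_i$. Let $f\in\BC[[u_1^2,\dots,u_n^2,h]]$ vanish at $u=0$. We write $\GG_f$ for the space $\BC[[u_1,\dots,u_n,h]]$ equipped with the operators
\[u_i\qquad\text{and}\qquad v_i=2h\,\partial_i+2(\partial_if),\qquad\text{where }\partial_i=\partial/\partial u_i .\]
One should think of $g\in\GG_f$ as standing for $g\,e^{f/h}$. If $u_i$ has weight $1$ and $h$ has weight $2$, both operators raise the weight, so power series in them converge. For $\gamma=\sum(a_i\mu_i+b_i\lambda_i)$ put $\hat\gamma=\sum(a_iu_i+b_iv_i)$. Then $[\hat\gamma,\hat\delta]=2h\,\gamma\cdot\delta$, so $X^\gamma=\exp\hat\gamma$ makes $\GG_f[h^{-1}]$ a $\TT(Z)$-module.

The {\em shape} $\tau$ of a cusp with basis $\mu,\lambda$ is the ratio of the translations by which $\lambda$ and $\mu$ act on a horosphere. Its imaginary part is non-zero. With our orientation conventions, the sign of this imaginary part is the same for all cusps of all oriented hyperbolic manifolds.

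\begin{prop}\label{hyp} Let $Y$ be compact, connected and oriented, with hyperbolic interior of finite volume and with $n\ge0$ boundary tori. For suitable bases of these tori, there are a series $f$ as above and an evaluation map $\Psi:K(Y)\to\GG_f[h^{-1}]$ with the following properties.
\begin{itemize}
\item[(i)] $f|_{h=0}=\frac14\sum\tau_iu_i^2+O(u^4)$, where the $\tau_i$ are the cusp shapes.
\item[(ii)] $\Psi(\emptyset)=1$, and for every link $L$ the series $\Psi(L)$ lies in $\GG_f$ and has constant term $\chi(L)$.
\end{itemize}
\end{prop}

To glue, let $M$ be compact and oriented, let $Z$ be a union of disjoint tori in its interior, and let $Y$ be $M$ cut along $Z$. Each torus $T\subset Z$ gives two oppositely oriented boundary tori $T^\pm$ of $Y$, and a class $\gamma\in H_1(T)$ gives classes $\gamma^\pm$. A linear map $\phi$ on $K(Y)$ is {\em balanced along $T$} if, for all $\gamma\in H_1(T)$ and $s\in K(Y)$,
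\[\phi\big((X^{\gamma^+}+X^{-\gamma^+})s\big)=\phi\big((X^{\gamma^-}+X^{-\gamma^-})s\big).\]
This says that a skein in $T\times[0,1]$ may be pushed to either side of $T$.

\begin{thm}\label{glue} A $\BQ(A)$-linear map on $K(Y)$ which is balanced along every torus of $Z$ is the composite of $K(Y)\to K(M)$ with a linear map on $K(M)$.
\end{thm}

Theorem~\ref{glue} is proved in \S\ref{s4}, Proposition~\ref{pants} in \S\ref{s5}, and Proposition~\ref{hyp} in \S\S\ref{s6}--\ref{s7}.

\section{Proof of Theorems \ref{main} and \ref{geom}}\label{s3}

In this section we take the statements of \S\ref{s2} for granted. We begin with three lemmas.

\begin{lem}\label{dec} Let $M$ be as in Theorem~\ref{geom}, and not a torus bundle over the circle. Then $M$ can be cut along tori into its hyperbolic pieces, copies of $P\times S^1$, and solid tori. Moreover each solid torus is glued to a copy of $P\times S^1$, and its meridian $m$ and the fiber $\lambda$ satisfy $|\lambda\cdot m|\ge2$.
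\end{lem}

\begin{proof} By geometrization (see \cite{AFW}), a minimal family of incompressible tori cuts $M$ into hyperbolic pieces and Seifert pieces. Our hypotheses imply that the base orbifold of a Seifert piece has Euler characteristic at most zero, and that it is not an annulus or a torus without cone points.

From the base remove a disc around each cone point. Then remove disjoint M\"obius bands so as to leave an orientable surface $F$. Either $F$ has negative Euler characteristic, or the base is a M\"obius band or a Klein bottle without cone points. In the first case cut $F$ into pairs of pants; over each of them the fibration is trivial. In the second case the base is itself a union of one or two M\"obius bands.

The part of $M$ over a cone disc is a solid torus of the required kind. The part over a M\"obius band is the twisted interval bundle over the Klein bottle. This also fibers over a disc with two cone points of order $2$, so it splits into one copy of $P\times S^1$ and two solid tori of the required kind.
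\end{proof}

Given modules $E^\pm$ over $\TT(T^\pm)$, call a bilinear form on $E^+\times E^-$ {\em balanced} if $\langle X^{\gamma^+}e,e'\rangle=\langle e,X^{\gamma^-}e'\rangle$ for all $\gamma$, $e$, $e'$.

\begin{lem}\label{pair} {\rm(a)} For any primitive classes $\lambda,\lambda'$ there is a balanced form on $\PP(\lambda,1)\times\PP(\lambda',1)$ with $\langle1,1\rangle=1$.

{\rm(b)} If $|\lambda\cdot m|\ge2$ and $|m\cdot\ell|=1$, there is a balanced form on $\PP(\lambda,1)\times\PP(m,-1)$ with $\langle1,(X^\ell-X^{-\ell})\cdot1\rangle\in\{1,2\}$.

{\rm(c)} For each $\varphi\in\SL_2(\BZ)$ there is a linear form $t$ on $\TT(T)$ with $t(1)=1$ and $t(X^\gamma c)=t(cX^{\varphi\gamma})$ for all $\gamma$ and $c$.
\end{lem}

\begin{proof} Suppose a group acts linearly on $\TT(T)$ and permutes the lines $\BQ(A)X^\gamma$. If the stabilizer of the line through $X^\delta$ fixes $X^\delta$, then there is an invariant linear form $t$ with $t(X^\delta)=1$ which vanishes on the lines of all other orbits.

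For (c), let $\gamma\in H_1(T)$ act by $c\mapsto X^{-\gamma}cX^{\varphi\gamma}$, and take $\delta=0$.

For (a) and (b), note that $\TT(T^-)$ is the opposite algebra of $\TT(T^+)$. Hence $\langle a\cdot1,b\cdot1\rangle=t(ba)$ is a balanced form on $\PP(\lambda,1)\times\PP(\lambda',\epsilon)$ whenever $t$ is invariant under the action
\[c\mapsto\epsilon^jX^{j\lambda'}cX^{k\lambda},\qquad(j,k)\in\BZ^2.\]
In (a) take $\delta=0$. In (b), where $\lambda'=m$ and $\epsilon=-1$, the action on lines is free, and we take $\delta=\ell$. Write $\lambda=\alpha\ell+\beta m$; we may assume $\alpha\ge2$. If $\alpha\ge3$ then $t(X^{-\ell})=0$. If $\alpha=2$ then $\beta$ is odd and $X^{\beta m}X^\ell X^{-\lambda}=X^{-\ell}$, so $t(X^{-\ell})=-1$.
\end{proof}

Put $R=\BC[[h]]$ and $R_N=R/h^NR$. An $R_N$-module is free if and only if it is flat, and this holds if and only if its $\Tor_1$ with $\BC$ vanishes.

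\begin{lem}\label{flat} Let $C$ be a complex of free $R_N$-modules in degrees $\ge0$. If $C/hC$ has homology only in degree $0$, then $H_0(C)$ is free. In particular, if commuting endomorphisms $D_1,\dots,D_k$ of a free $R_N$-module $G$ form a regular sequence on $G/hG$, then $G/\sum D_iG$ is free.
\end{lem}

\begin{proof} The quotients $h^jC/h^{j+1}C$, $j<N$, are copies of $C/hC$. So $C$ is a free resolution of $H_0(C)$, and $\Tor_1(H_0(C),\BC)=H_1(C/hC)=0$. For the second statement use the Koszul complex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{geom}]
If $M$ is a torus bundle, it has no hyperbolic piece. Cutting along a fiber $T$ gives $K(Y)=K(T)\subset\TT(T)$, and we apply Theorem~\ref{glue} to the form of Lemma~\ref{pair}(c).

Otherwise cut $M$ as in Lemma~\ref{dec} to obtain $Y$. The space $K(Y)$ is the tensor product of the skein modules of the pieces. Apply to it the tensor product of the evaluation maps of Proposition~\ref{pants}, formula (\ref{solid}) and Proposition~\ref{hyp}. For each torus which has no hyperbolic side, contract the two corresponding factors of the target with a form from Lemma~\ref{pair}(a) or (b).

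Let $T_1,\dots,T_r$ be the remaining tori. Each of their $2r$ sides lies in a hyperbolic piece or in a copy of $P\times S^1$. Give each side a variable $u$. On a side of the second kind, $x\mapsto e^u$ embeds $\PP(\lambda,1)$ in $\GG_0[h^{-1}]$. Multiplying the series together, we get a map
\[\psi:K(Y)\to\GG_F[h^{-1}],\]
where $F$ is the sum of the series $f$ of the hyperbolic pieces. It is balanced along the contracted tori, and linear over the skein algebras of the $T_j^\pm$. Since $\psi(\emptyset)$ is a non-zero integer, we may rescale so that $\psi(\emptyset)=1$. Then for a link $L$ in the hyperbolic pieces, $\psi(L)$ lies in $\GG_F$ and has constant term $\chi(L)$.

For $\gamma\in H_1(T_j)$ consider the operator $D_\gamma=\hat\gamma^+-\hat\gamma^-$ on $\GG_F$. These operators commute, because $T_j^+$ and $T_j^-$ are oppositely oriented. Modulo $h$, the operator $D_\gamma$ is multiplication by a power series without constant term, whose linear part is
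\[l^+(\gamma)\,u^+-l^-(\gamma)\,u^-.\]
Here $u^\pm$ are the variables of $T_j^\pm$, and on each side $l(a\mu+b\lambda)=a+b\tau$, where $\tau$ is the cusp shape on a hyperbolic side and $\tau=0$ otherwise.

The forms $l^+$ and $l^-$ are not proportional over $\BC$. Indeed, on a hyperbolic side $l$ is an isomorphism $H_1(T_j;\BR)\to\BC$, while on a side of the other kind it has real rank one. If both sides are hyperbolic, the two isomorphisms induce opposite orientations on $H_1(T_j;\BR)$.

So, as $\gamma$ runs through bases of the $H_1(T_j)$, the $2r$ operators $D_\gamma$ reduce modulo $h$ to a system of coordinates of $\BC[[u]]$. By Lemma~\ref{flat}, the quotient of $\GG_F/h^N\GG_F$ by their images is free over $R_N$, with basis $1$. In the limit we obtain an $R$-linear map $I:\GG_F\to R$ which kills the image of every $D_\gamma$. It satisfies $I(1)=1$, and $I(g)$ has the same constant term as $g$.

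Since $\hat\gamma^+$ and $\hat\gamma^-$ commute, we have $X^{\gamma^+}-X^{\gamma^-}=(e^{D_\gamma}-1)X^{\gamma^-}$. The image of this operator lies in the image of $D_\gamma$. Hence $I\circ\psi$ is balanced along the $T_j$ as well, and Theorem~\ref{glue} gives $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A derivation of $\emptyset=0$ uses finitely many links and isotopies. It would therefore be valid in a compact submanifold of $M$, and hence in the double of that submanifold. So we may assume that $M$ is closed, and also connected. Przytycki's isomorphism $K(M_1)\otimes K(M_2)\simeq K(M_1\#M_2)$ \cite{P3} sends $\emptyset\otimes\emptyset$ to $\emptyset$, so we may assume that $M$ is prime. The case $M=S^2\times S^1$ is in \cite{HP2}. If $\pi_1(M)$ is finite, then $M$ is a rational homology sphere and \cite[Theorem 1.7]{DKS} applies. Theorem~\ref{geom} covers all other cases.
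\end{proof}

\begin{proof}[Proof of Corollary~\ref{field}]
The numbers $\chi(L)$, for links $L$ in the hyperbolic pieces, are closed under products, so they span the number field $k$ over $\BQ$. Choose links $L_j$ for which they form a basis. A non-trivial relation $\sum c_j(A)L_j=0$ can be scaled so that the $c_j$ are polynomials which do not all vanish at $A=1$. Applying $\Phi$ and setting $h=0$ gives $\sum c_j(1)\chi(L_j)=0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{glue}}\label{s4}

For finite sets $\xi,\xi'$ of framed points on a torus $T$, let $\Hom(\xi,\xi')$ be the skein module of tangles in $T\times[0,1]$ from $\xi$ to $\xi'$.

\begin{lem}\label{res} If $\xi$ has an even number of points, then the identity of $\xi$ is a finite sum $\sum f_ig_i$ with $g_i\in\Hom(\xi,\emptyset)$ and $f_i\in\Hom(\emptyset,\xi)$.
\end{lem}

\begin{proof} Let $\xi$ have $n\ge2$ points. Let $J$ be the two-sided ideal of $\Hom(\xi,\xi)$ spanned by composites which pass through a set of $n-2$ points. By induction it suffices to show that $1\in J$.

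Conjugating by a framed braid, we may assume that $T=\BR^2/\BZ^2$ and that $\xi$ consists of the points $p_k=(k\varepsilon,k\varepsilon)$, for a small $\varepsilon$, all framed by the vector $(1,-1)$. We give every braid this constant framing. Let $\sigma_k$ be the half twist exchanging $p_k$ and $p_{k+1}$. Let $a_k$ and $b_k$ be the braids which move $p_k$ once around $T$ in the directions $(1,0)$ and $(0,1)$. The following relations hold in the braid group of the torus.
\begin{itemize}
\item $a_{k+1}=\sigma_k^{\pm1}a_k\sigma_k^{\pm1}$ and $b_{k+1}=\sigma_k^{\pm1}b_k\sigma_k^{\pm1}$, for suitable signs.
\item $a_1b_2a_1^{-1}b_2^{-1}$ is conjugate to $\sigma_1^{\pm2}$, because the two paths cross exactly once.
\item $a_1\cdots a_n$ and $b_1\cdots b_n$ commute, because they are translations of all of $\xi$.
\end{itemize}
Modulo $J$, the Kauffman relation makes each $\sigma_k$ equal to $A^{\pm1}$. Then all $a_k$ are scalar multiples of $a_1$, all $b_k$ are scalar multiples of $b_1$, and $a_1b_1=A^{\pm2}b_1a_1$. The third relation now gives $A^{2n^2}-1\in J$. This scalar is invertible, so $1\in J$.
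\end{proof}

Let $\phi$ be balanced, and fix a collar $Z\times[-1,1]$ in $M$. Cutting $M$ along any level $Z_t=Z\times\{t\}$ gives a manifold which we identify with $Y$. Let $L$ be a link in $M$. If $L$ has odd intersection number with some torus of $Z$, put $\Phi(L)=0$. Otherwise choose a level $Z_t$ transverse to $L$. In a thin neighborhood of each torus of $Z_t$, replace $L$ by a sum as in Lemma~\ref{res}. The result is a skein which misses $Z_t$, and we let $\Phi(L)$ be the value of $\phi$ on it.

This does not depend on the choices. To see it, make the replacements at two different levels $t$ and $t'$ simultaneously. Each term of the result misses both levels, and its part between them is a skein in $Z\times[t,t']$. As $\phi$ is balanced, we get the same value whether we cut at $t$ or at $t'$. If we cut at $t$, the replacement at $t'$ does not change the class in $K(Y)$, so it can be undone. The same holds with $t$ and $t'$ exchanged. So the two choices give the same value. Two choices at a single level can both be compared with a choice at another level.

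Every isotopy is a composite of isotopies supported in small balls, and a small ball misses some level transverse to the link. Hence $\Phi(L)$ is an isotopy invariant. For the same reason it satisfies the Kauffman relations. Finally $\Phi(L)=\phi(L)$ when $L$ misses $Z$. \qed

\section{Verlinde numbers and the proof of Proposition \ref{pants}}\label{s5}

Here we use an analogue of the evaluation map of \cite{GM} in genus zero, taking germs in the colors of the fibers. Write $Y=P\times S^1$.

\begin{lem}\label{cyc} The empty link generates $K(Y)$ as a $K(\partial Y)$-module.
\end{lem}

\begin{proof} We argue as in \cite{MD,MS}. Project a link generically to $P$. Over a double point, join the two strands by an arc of the fiber, and apply the Kauffman relation in a neighborhood of this arc. The two resulting links project to the two smoothings. So $K(Y)$ is spanned by links whose projection is a closed embedded $1$-manifold in $P$. Any such $1$-manifold can be isotoped into a collar of $\partial P$.
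\end{proof}

View $Y$ as the complement of three fibered solid tori in $S^2\times S^1$. By \cite{HP2}, the space $K(S^2\times S^1)$ has basis $\emptyset$. For $s\in K(Y)$ and $a=(a_1,a_2,a_3)$ with $a_i\ge0$, place $e_{a_i}$ in the $i$-th solid torus. The union with $s$ is a multiple of $\emptyset$, and we denote the coefficient by $\langle s\rangle(a)\in\BQ(A)$.

For $k>0$ a fiber colored $e_k$ is zero in $K(S^2\times S^1)$, since its meridian is also a trivial loop in its complement. So $\langle\emptyset\rangle(a)$ is the coefficient of $e_0$ in $e_{a_1}e_{a_2}e_{a_3}$. This is the Verlinde number of the sphere with three colored points. It equals $1$ if $|a|=a_1+a_2+a_3$ is even and the triangle inequalities hold, and it equals $0$ otherwise.

Let $\mathcal E$ be the space of $\BQ(A)$-valued functions of $a$, where two functions are identified if they agree wherever the three numbers $|a|-2a_i$ are all sufficiently large. Let $\mu_i$ be the meridian of the $i$-th solid torus. Make $\mathcal E$ a $\TT(\partial Y)$-module by letting $X^{\mu_i}$ multiply by $x_i=-A^{2a_i+2}$, and letting $X^{\lambda_i}$ substitute $a_i+1$ for $a_i$. The map $s\mapsto\langle s\rangle\in\mathcal E$ commutes with the curves $\mu_i$ and $\lambda_i$, by the description of $K(V)$ in \S\ref{s2}. So it is an evaluation map. In $\mathcal E$ we have
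\[\langle\emptyset\rangle=\tfrac12+\tfrac12(-1)^{|a|}.\]

The monomials in $x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}$, together with their products with $(-1)^{|a|}$, are non-zero multiples of distinct characters of $\BZ^3$. The regions defining $\mathcal E$ contain arbitrarily large cubes, so these functions are linearly independent in $\mathcal E$. Thus $\mathcal E$ contains the direct sum of submodules
\[\BQ(A)[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}]\ \oplus\ (-1)^{|a|}\,\BQ(A)[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}],\]
and the first summand is $\bigotimes_i\PP(\lambda_i,1)$. By Lemma~\ref{cyc}, every $\langle s\rangle$ lies in this direct sum. Twice its component in the first summand is the map we want. \qed

\section{Deforming the holonomy character}\label{s6}

In this section and the next, $Y$ is as in Proposition~\ref{hyp}. We write $S(\cdot)$ for the skein module over $R=\BC[[h]]$, with $A=e^h$, and we put $D=S(\partial Y\times[0,1])$. We begin by recalling the facts we need.

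(A) For a compact connected oriented $3$-manifold $M$, disjoint union makes $S(M)/hS(M)$ a commutative ring. A spin structure identifies it with the ring of functions on the $\SL_2(\BC)$ character scheme $\XX(M)$ of $\pi_1(M)$. A framed knot goes to its trace function, up to a sign determined by the spin structure and the framing \cite{Bu,PS,Ba}. We fix a spin structure on $Y$ and restrict it to submanifolds. It determines a lift $\rho$ of the holonomy, and the character of $\rho$ is then the homomorphism $\chi$ of \S\ref{s1}.

(B) The skein module of a thickened surface, and in particular of a handlebody, is free. Attaching a $2$-handle divides the skein module by the handle slide relations, and attaching a $3$-handle does not change it \cite{P2}.

(C) The scheme $\XX(Y)$ is smooth of dimension $n$ at $\chi$. The traces of any non-trivial peripheral elements, one for each cusp, are local coordinates there (see \cite{W} for $n=0$, and \cite{Th,MP} for $n>0$). Let $e^{u_i}$ and $e^{v_i}$ be the eigenvalues of $\mu_i$ and $\lambda_i$ on a common eigenvector, with signs normalized so that $u_i=v_i=0$ at $\chi$. Then $v_i/u_i$ tends to $\tau_i$ as the character tends to $\chi$ \cite{Th,NZ}.

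Along a closed horocycle, the framing by the cusp torus is carried by a one-parameter unipotent subgroup. So $\chi$ takes the value $+2$ on every essential simple closed curve of $\partial Y$. In other words, the restriction of $\chi$ to $D/hD$ is given by $X^\gamma\mapsto1$.

Choose a basis $\mu_i,\lambda_i$ on each boundary torus. By (C), the elements $U_i=\mu_i-2\in D$ reduce to local coordinates at $\chi$.

\begin{lem}\label{def} There are an action of $D$ on $Q=\BC[[U_1,\dots,U_n,h]]$ by continuous $R$-linear operators, in which $U_i$ acts by multiplication, and a $D$-linear map $S(Y)\to Q$ which sends $\emptyset$ to $1$. Modulo $h$, this map is Taylor expansion at $\chi$, and each element of $D$ acts as multiplication by its Taylor series.
\end{lem}

\begin{proof} Choose a Heegaard splitting $Y=H\cup_\Sigma W$ of genus $g\ge2$. Here $H$ is a handlebody, and $W$ is a compression body obtained by adding $1$-handles to $\partial Y\times[0,1]$ (a handlebody if $n=0$). Put $B=S(\Sigma\times[0,1])$. Then $S(H)$ is a cyclic right $B$-module, $S(W)$ is a cyclic left $B$-module, and $D$ acts on $S(W)$ commuting with $B$. A link in $W$, together with a band used for a handle slide, can be pushed into a collar of $\Sigma$. So (B) gives
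\begin{equation}\label{heeg} S(Y)=S(H)\otimes_BS(W).\end{equation}

Let $\OO_\Sigma$, $\OO_H$, $\OO_W$ and $\OO_Y$ be the local rings of the four character schemes at the restrictions of $\chi$. These restrictions are irreducible characters. The rings $\OO_\Sigma$ and $\OO_H$ are regular of dimensions $6g-6$ and $3g-3$. The group $\pi_1(W)$ is the free product of $n$ copies of $\BZ^2$ and a free group of rank $g-n$. The scheme of commuting pairs in $\SL_2(\BC)$ is irreducible of dimension $4$, and it is smooth at every pair which is not central. Hence $\XX(W)$ is irreducible, and $\OO_W$ is regular of dimension $3g-3+n$.

The quotient $\OO_H$ of $\OO_\Sigma$ is defined by a regular sequence of length $3g-3$. This sequence cuts $\OO_W$ down to $\OO_Y$, which has dimension $n$. It is therefore a regular sequence in $\OO_W$ too, and
\begin{equation}\label{tor} \Tor_j^{\OO_\Sigma}(\OO_H,\OO_W)=0\qquad(j>0).\end{equation}

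Let $\bar S$ be the quotient of $S(W)$ by its $h$-torsion. Then $\bar S/h\bar S$ is the quotient of the ring of functions on $\XX(W)$ by an ideal $\mathfrak a$, the image of the torsion. Filling the tori of $\partial Y$ along any slopes $\gamma_i$ turns $W$ into a handlebody, whose skein module is free. So $\mathfrak a$ vanishes on the characters of all representations which send each $\gamma_i$ to $\pm I$, with signs determined by the slopes. As the slopes vary, these characters are Zariski dense in $\XX(W)$, since diagonalizable pairs are dense among commuting pairs. Thus $\mathfrak a$ is nilpotent, and the localization of $\bar S/h\bar S$ at $\chi$ is $\OO_W$.

Now fix $N$. The ring $B/h^NB$ is commutative modulo $h$, so $(\ad b)^N=0$ for each of its elements $b$. It follows that the elements with $\chi(b)\ne0$ satisfy the Ore conditions on both sides. Invert them, and denote the localizations of $B/h^NB$, $S(H)/h^NS(H)$ and $\bar S/h^N\bar S$ by $B_N$, $E_N$ and $E'_N$. Localization is exact. So these are flat over $R_N$, and their reductions modulo $h$ are $\OO_\Sigma$, $\OO_H$ and $\OO_W$.

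Take a free resolution of $E_N$ over $B_N$. By flatness over $R_N$, it reduces modulo $h$ to a free resolution of $\OO_H$ over $\OO_\Sigma$. Tensor it with $E'_N$ over $B_N$. By (\ref{tor}) and Lemma~\ref{flat}, the module
\[Q_N=E_N\otimes_{B_N}E'_N\]
is free over $R_N$, with $Q_N/hQ_N=\OO_Y$. The algebra $D$ acts on it, and (\ref{heeg}) gives a $D$-linear map $S(Y)\to Q_N$.

The commuting operators $U_1^k,\dots,U_n^k$ form a regular sequence on $\OO_Y$. By Lemma~\ref{flat}, the quotient $Q_N/\sum U_i^kQ_N$ is free over $R_N$, of rank $k^n$. By Nakayama's lemma, the image of $\emptyset$ generates it over $R_N[U]/(U_1^k,\dots,U_n^k)$. Comparing dimensions, it is free of rank one over this ring. The inverse limit over $k$ and $N$ is therefore $Q$. Since $D$ is commutative modulo $h$, we have $D\,U_i^{k+N}\subset U_i^kD+h^ND$. So the action of $D$ passes to the limit and is continuous.
\end{proof}

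For $n=0$, Lemma~\ref{def} already proves Proposition~\ref{hyp}.

\section{Proof of Proposition \ref{hyp}}\label{s7}

Let $n>0$. The kernel of $H_1(\partial Y;\BZ/2)\to H_1(Y;\BZ/2)$ is isotropic, so it does not contain the homology of any boundary torus. We may therefore choose the bases so that for each $i$ there is a class $\omega_i\in H^1(Y;\BZ/2)$ with
\[\omega_i(\mu_i)=1,\qquad\omega_i(\lambda_i)=0.\]

Let $\WW$ be the algebra of formal power series in $u_i$, $v_i$ and $h$, with $[v_i,u_i]=2h$ and all other pairs of generators commuting. We give $u_i$ and $v_i$ weight $1$ and $h$ weight $2$. Let $\WW^+$ be the subalgebra fixed by each of the sign changes $(u_i,v_i)\mapsto(-u_i,-v_i)$. It is topologically generated by $h$ and the elements $u_i^2$, $u_iv_i$ and $v_i^2$. The formula $X^\gamma=\exp\hat\gamma$ embeds $D$ in $\WW^+$, and $D\cap h\WW^+=hD$.

\begin{lem}\label{ext} The action of $D$ on $Q$ extends by continuity to $\WW^+$.
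\end{lem}

\begin{proof} Let $\nn\subset D$ be the ideal of elements of weight at least $2$, that is, the kernel of $\chi$. The completion of $D/hD$ at $\chi$ is $\WW^+/h\WW^+$. The $k$-th power of the maximal ideal of this ring consists of the series of order at least $2k$. By induction on $k$, it follows that $D$ is dense in $\WW^+$ and that $\nn^k$ consists of all elements of $D$ of weight at least $2k$. So $\WW^+$ is the $\nn$-adic completion of $D$.

Let $\mathfrak m$ be the maximal ideal of $Q$. It suffices to show that $\nn\,\mathfrak m^k\subset\mathfrak m^{k+1}$. We have $\nn\cdot1\subset\mathfrak m$ by Lemma~\ref{def}. We also have $[\nn,\nn]\subset h\nn$, because such a commutator is divisible by $h$ and has weight at least $4$. For $a\in\nn$, moving $a$ to the right therefore expresses $aU^\alpha$ as a sum of terms in $U^{\alpha-\beta}h^{|\beta|}\nn$. Applying this to $1$ gives the claim.
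\end{proof}

Since $U_i=u_i^2+O(u_i^4)$, we may write $Q=\BC[[u_1^2,\dots,u_n^2,h]]$.

\begin{lem}\label{norm} There are a series $f$ satisfying {\rm(i)} and numbers $\epsilon_i\in\{0,1\}$ such that multiplication by $u^\epsilon=\prod u_i^{\epsilon_i}$ is a $\WW^+$-linear map $Q\to\GG_f$.
\end{lem}

\begin{proof} Put $E_i=u_iv_i$. Since $[E_i,u_j^2]=2h\,u_i\partial_i(u_j^2)$, the element $E_i$ acts on $Q$ as $2h\,u_i\partial_i+a_i$, where $a_i=E_i\cdot1$. The $E_i$ commute, so $u_j\partial_ja_i=u_i\partial_ia_j$. Comparing coefficients, we find
\[a_i=c_i+2u_i\partial_if,\]
with $c_i\in R$ and a single series $f\in Q$ vanishing at $u=0$. Now use the identity
\begin{equation}\label{cas} u_i^2v_i^2=E_i(E_i-2h).\end{equation}
Applying it to $1$ and setting $u=0$ gives $c_i(c_i-2h)=0$. So $c_i=2h\epsilon_i$ with $\epsilon_i\in\{0,1\}$.

On $\GG_f$ the element $E_i$ acts as $2h\,u_i\partial_i+2u_i\partial_if$. Hence multiplication by $u^\epsilon$ commutes with $E_i$, and it obviously commutes with $u_i^2$. It commutes with $v_i^2$ by (\ref{cas}), because $u_i^2$ is injective on $\GG_f$. So it is $\WW^+$-linear.

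Modulo $h$, the series $a_i$ is the Taylor series at $\chi$ of the function $u_iv_i$ of (C). Its quadratic part is $\tau_iu_i^2$, which gives (i).
\end{proof}

Let $\Psi$ be the composite $S(Y)\to Q\to\GG_f$. It extends to an evaluation map $K(Y)\to\GG_f[h^{-1}]$. For a link $L$, the series $\Psi(L)$ is $u^\epsilon$ times an element of $Q$ with constant term $\chi(L)$, and $\Psi(\emptyset)=u^\epsilon$. So the next lemma finishes the proof of Proposition~\ref{hyp}.

\begin{lem}\label{par} All the $\epsilon_i$ are zero.
\end{lem}

\begin{proof} Suppose, say, that $\epsilon_1=1$. We show that $\chi$ would then survive a Dehn filling.

For a link $L\subset Y$, divide $\Psi(L)\,e^{f/h}$ by $\prod_{j>1}u_j^{\epsilon_j}$, and put $u_j=0$ for $j>1$. Call the result $\Psi_L(u_1)$. It is odd in $u_1$, and its value at an integer multiple of $h$ is a well-defined element of $R$. Acting on $L$ by the curve $\mu_1$ multiplies $\Psi_L$ by $e^{u_1}+e^{-u_1}$. Acting by $\lambda_1$ replaces it with $\Psi_L(u_1+2h)+\Psi_L(u_1-2h)$.

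Let $Y'=Y\cup V$ be the filling with meridian $\mu_1$ and longitude $\lambda_1$. Define $\phi:K(Y)\otimes K(V)\to\BC((h))$ by
\[\phi(L\otimes e_k)=(-1)^{\omega_1(L)}\,\Psi_L\big((2k+2)h\big).\]
The curve $\mu_1$, applied to either factor, multiplies this by $-A^{2k+2}-A^{-2k-2}$. The curve $\lambda_1$, applied to either factor, replaces it with the sum of the values for $k+1$ and $k-1$. For $k=0$ this uses $\Psi_L(0)=0$. So $\phi$ is balanced. By Theorem~\ref{glue}, the series
\[\phi(L\otimes\emptyset)=\pm2h\big(\chi(L)+O(h)\big)\]
depends only on the isotopy class of $L$ in $Y'$.

Sliding a knot over the meridian disc of $V$, we conclude that $\tr\rho(c\mu_1)=\pm\tr\rho(c)$ for every $c\in\pi_1(Y)$. But $\rho(\mu_1)$ is a non-trivial parabolic element, and we can choose $c$ so that $\rho(c)$ moves its fixed point. Then $|\tr\rho(c\mu_1^k)|$ tends to infinity with $k$. This is a contradiction.
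\end{proof}

\section{Further comments}\label{s8}

\subsection{What remains open} The bracket we obtain is an isotopy invariant of links in a fixed manifold. It depends on choices, such as the decomposition in Lemma~\ref{dec}, and we have not shown that it is invariant under diffeomorphisms of $M$.

\begin{ques}\label{q1} Does every closed oriented $3$-manifold have a Kauffman bracket which is invariant under all orientation-preserving diffeomorphisms?
\end{ques}

\begin{ques}\label{q2} Is $\ev(\emptyset)\ne0$ for every closed oriented $3$-manifold? That is, is the Witten--Reshetikhin--Turaev invariant always non-zero at infinitely many roots of unity?
\end{ques}

Since $\ev$ is invariant under such diffeomorphisms, a positive answer to Question~\ref{q2} would also settle Question~\ref{q1}. Theorem~\ref{main} is a necessary condition for both.

One cannot in general ask for values in $\BZ[A^{\pm1}]$. The bracket on $S^2\times S^1$ is unique, and it takes a monomial value on the $(2,1)$-cable of the fiber. On $(S^2\times S^1)\#(S^2\times S^1)$ the bracket is again unique, and the connected sum of two such knots has a monomial divided by $A^2+A^{-2}$ as its value.

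\subsection{Connections with earlier work} Theorem~\ref{glue} is closely related to the description of the skein category of the torus by Gunningham, Jordan and Vazirani \cite{GJV}, which Kinnear \cite{Ki} used to compute the dimension of $K(M)$ for torus bundles. We gave a direct proof of the part we need. The removal of strands crossing a torus also occurs in Carrega's work on the $3$-torus \cite{C}.

The maps we build for Seifert pieces are relative versions of the polynomial of March\'e and Santharoubane \cite{MS}. They correspond to the leading term of the Verlinde formula in \cite{GM}. For instance, our form on $\Sigma_g\times S^1$, $g\ge2$, takes the value $k+1$ on a fiber colored $e_k$.

The idea of treating the skein modules of a Heegaard splitting as modules over a deformation quantization, in the sense of Kashiwara and Schapira \cite{KS}, comes from \cite{GJS} and from Gunningham and Safronov \cite{GS}. For closed hyperbolic manifolds, Lemma~\ref{def} is the standard computation of that theory at a transverse intersection point. For cusped manifolds, the series $e^{f/h}$ is modeled on the perturbative Chern--Simons series of Dimofte, Gukov, Lenells and Zagier \cite{DGLZ}. Garoufalidis and Yu \cite{GY} obtain a different evaluation of skeins in cusped manifolds from the $3$D index. What allows us to pass to closed manifolds is Lemma~\ref{par}: the maps of all the pieces are even at the same point $X^\gamma=1$ of each torus, so they can be glued even when the underlying representations cannot.

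\begin{thebibliography}{DGLZ}

\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl, H. Wilton, {\em $3$-manifold groups}, EMS Series of Lectures in Mathematics, 2015.

\bibitem[Ba]{Ba} J. W. Barrett, Skein spaces and spin structures, {\em Math. Proc. Cambridge Philos. Soc.} 126 (1999).

\bibitem[Be]{Be} G. Belletti, Dimension bounds on skein modules, arXiv:2611.40393.

\bibitem[Bu]{Bu} D. Bullock, Rings of $\SL_2(\BC)$-characters and the Kauffman bracket skein module, {\em Comment. Math. Helv.} 72 (1997).

\bibitem[C]{C} A. Carrega, Nine generators of the skein space of the $3$-torus, {\em Algebr. Geom. Topol.} 17 (2017).

\bibitem[DKS]{DKS} R. Detcherry, E. Kalfagianni, A. S. Sikora, Kauffman bracket skein modules of small $3$-manifolds, {\em Adv. Math.} 467 (2025), 110169; arXiv:2305.16188.

\bibitem[DW]{DW} R. Detcherry, M. Wolff, A basis for the Kauffman skein module of the product of a surface and a circle, {\em Algebr. Geom. Topol.} 21 (2021).

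\bibitem[DGLZ]{DGLZ} T. Dimofte, S. Gukov, J. Lenells, D. Zagier, Exact results for perturbative Chern--Simons theory with complex gauge group, {\em Commun. Number Theory Phys.} 3 (2009).

\bibitem[FG]{FG} C. Frohman, R. Gelca, Skein modules and the noncommutative torus, {\em Trans. Amer. Math. Soc.} 352 (2000).

\bibitem[GY]{GY} S. Garoufalidis, T. Yu, The 3d-index of the 3d-skein module via the quantum trace map, preprint (2024).

\bibitem[GM]{GM} P. M. Gilmer, G. Masbaum, On the skein module of the product of a surface and a circle, {\em Proc. Amer. Math. Soc.} 147 (2019); arXiv:1804.05746.

\bibitem[GJS]{GJS} S. Gunningham, D. Jordan, P. Safronov, The finiteness conjecture for skein modules, {\em Invent. Math.} 232 (2023).

\bibitem[GJV]{GJV} S. Gunningham, D. Jordan, M. Vazirani, Skeins on tori, preprint (2024).

\bibitem[GS]{GS} S. Gunningham, P. Safronov, Deformation quantization and perverse sheaves, preprint (2023).

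\bibitem[HP1]{HP1} J. Hoste, J. H. Przytycki, The $(2,\infty)$-skein module of lens spaces; a generalization of the Jones polynomial, {\em J. Knot Theory Ramifications} 2 (1993).

\bibitem[HP2]{HP2} J. Hoste, J. H. Przytycki, The Kauffman bracket skein module of $S^1\times S^2$, {\em Math. Z.} 220 (1995).

\bibitem[KS]{KS} M. Kashiwara, P. Schapira, Deformation quantization modules, {\em Ast\'erisque} 345 (2012).

\bibitem[K]{K} L. H. Kauffman, State models and the Jones polynomial, {\em Topology} 26 (1987).

\bibitem[Ki]{Ki} P. Kinnear, Skein module dimensions of mapping tori of the $2$-torus, preprint (2023).

\bibitem[MS]{MS} J. March\'e, R. Santharoubane, Asymptotics of quantum representations of surface groups, arXiv:1607.00664.

\bibitem[MP]{MP} P. Menal-Ferrer, J. Porti, Local coordinates for $\SL(n,\BC)$-character varieties of finite-volume hyperbolic $3$-manifolds, {\em Ann. Math. Blaise Pascal} 19 (2012).

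\bibitem[MD]{MD} M. Mroczkowski, M. K. Dabkowski, KBSM of the product of a disk with two holes and $S^1$, {\em Topology Appl.} 156 (2009).

\bibitem[NZ]{NZ} W. D. Neumann, D. Zagier, Volumes of hyperbolic three-manifolds, {\em Topology} 24 (1985).

\bibitem[P1]{P1} J. H. Przytycki, Skein modules of $3$-manifolds, {\em Bull. Polish Acad. Sci. Math.} 39 (1991).

\bibitem[P2]{P2} J. H. Przytycki, Fundamentals of Kauffman bracket skein modules, {\em Kobe J. Math.} 16 (1999).

\bibitem[P3]{P3} J. H. Przytycki, Kauffman bracket skein module of a connected sum of $3$-manifolds, {\em Manuscripta Math.} 101 (2000).

\bibitem[PS]{PS} J. H. Przytycki, A. S. Sikora, On skein algebras and $\SL_2(\BC)$-character varieties, {\em Topology} 39 (2000).

\bibitem[Th]{Th} W. P. Thurston, {\em The geometry and topology of three-manifolds}, Princeton lecture notes, Chapter 5.

\bibitem[T]{T} V. G. Turaev, The Conway and Kauffman modules of a solid torus, {\em Zap. Nauchn. Sem. LOMI} 167 (1988).

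\bibitem[W]{W} A. Weil, Remarks on the cohomology of groups, {\em Ann. of Math.} 80 (1964).

\end{thebibliography}

\end{document}
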